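\documentclass[12pt]{amsart}
\usepackage[left=3cm,top=3cm,right=3cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Ebb}{\mathbb E}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ecal}{\mathcal E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title{The hot spots conjecture for an open set of convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq3$, we prove the hot spots conjecture for a set of convex domains that is open in the Hausdorff topology. The set contains all ellipsoids, as well as all sufficiently stretched copies of any smooth convex domain with positive Gauss curvature. Second Neumann eigenfunctions of its members have no interior critical points. No symmetry or regularity is required of the nearby domains, which may for instance be polytopes. In dimension three we prove more: whenever the conjecture holds for a smooth convex domain with positive Gauss curvature, it holds for every convex domain near it. The main tool is a monotonicity inequality that controls the Hessian of an eigenfunction through arbitrarily many scales near a convex boundary.
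\end{abstract}

\maketitle

\section{Introduction}
Let $n\geq3$, and let $K\subseteq\Rbb^n$ be a \textit{convex domain}, by which we mean a non-empty bounded open convex set. This paper concerns the Neumann eigenvalue problem
\begin{equation}\label{neumann}
\begin{cases}
-\Delta u=\mu u&\text{in }K,\\
\partial_\nu u=0&\text{on }\partial K,
\end{cases}
\end{equation}
understood in the weak sense, where $\nu$ is the outer unit normal. We write $0=\mu_1<\mu_2\leq\cdots$ for its eigenvalues. We say that $K$ \textit{has no hot spots} if every second Neumann eigenfunction attains its maximum and minimum only on $\partial K$. Convergence and neighborhoods of convex domains always refer to the Hausdorff distance. A point of $\partial K$ is \textit{smooth} if $\partial K$ is of class $C^\infty$ near it. Eigenfunctions are smooth up to the boundary near such points.

Rauch's hot spots conjecture \cite{rauch,BB} predicts that second Neumann eigenfunctions have no interior extrema. In the plane it can fail when the domain has holes \cite{BW}. It was proved for lip domains \cite{AB04}, for triangles \cite{JM}, and for several families of non-convex polygons by Hatcher \cite{hatcher}, who also recorded the expectation that it should hold for contractible domains of low dimension. In dimension two this has since been confirmed by OpenAI \cite{openai} for smooth domains, and by Deng, Jiang, Yang and Zou \cite{DJYZ} for Lipschitz domains. In dimension three, however, Atar and Burdzy \cite{AB26} have found a starlike counterexample, and de Dios Pont \cite{dDP} has found convex counterexamples in high dimensions. The principal remaining case is that of convex domains in low dimensions, above all in $\Rbb^3$.

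For $n\geq3$ there are positive results for cylinders \cite{kawohl}, for certain rotationally symmetric domains \cite{CLW}, and for analogues of lip domains \cite{KR}. Each of these hypotheses can be destroyed by an arbitrarily small perturbation, and we are not aware of any open set of convex domains in dimension $n\geq3$ on which the conjecture was known. We produce such sets in every dimension, and in $\Rbb^3$ we prove a general stability theorem. We do not settle the conjecture for all convex domains in $\Rbb^3$, and our neighborhoods, which come from compactness arguments, are not explicit. The subsections below contain the precise statements.

\subsection{Nearly ellipsoidal domains}

\begin{thm}\label{ellthm}
Every ellipsoid in $\Rbb^n$ has a neighborhood $\mathcal U$ in the space of convex domains with the following property. If $K\in\mathcal U$, then no second Neumann eigenfunction of $K$ has a critical point in $K$. In particular, $K$ has no hot spots.
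\end{thm}

For planar convex domains close to a disk, this is a theorem of Miyamoto \cite{miyamoto}. His proof rests on the way nodal lines separate the plane, and it does not carry over to higher dimensions.

Even for the ball, Theorem \ref{ellthm} does not follow from the continuity of eigenfunctions with respect to the domain. That continuity places the extrema near the boundary. To place them on the boundary one would like second derivatives to converge. But second derivatives are in general unbounded near the edges of a polytope, and even the gradients need not converge uniformly.

\begin{coro}\label{examples}
Second Neumann eigenfunctions of the following domains have no interior critical points:
\begin{enumerate}
\item convex domains whose isoperimetric ratio is sufficiently close, depending only on $n$, to that of a ball;
\item the parallel domains $K+B(0,t)$ of any convex domain $K$, for all large $t$;
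\item almost surely for all large $N$, the interior of the convex hull of the first $N$ terms of a sequence of independent uniform points in an ellipsoid.
\end{enumerate}
\end{coro}

\subsection{Long domains}
The next result shows that resemblance to an ellipsoid is not needed.

\begin{thm}\label{longthm}
Let $K\subseteq\Rbb^n$ be a smooth convex domain with positive Gauss curvature, and let
$$K^L=\{(Lx_1,x_2,\dots,x_n):x\in K\}.$$
For every sufficiently large $L$, the domain $K^L$ has a neighborhood with the property stated in Theorem \ref{ellthm}.
\end{thm}

The proof locates the critical points of a second Neumann eigenfunction of $K^L$ near the two tips. This may be compared with Steinerberger's theorem \cite{steinerberger} that the extrema in a planar convex domain lie within a bounded number of inradii of the tips.

\subsection{Stability in dimension three}
In $\Rbb^3$ we need no information about the eigenfunctions beyond the conjecture itself.

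\begin{thm}\label{threethm}
Let $K\subseteq\Rbb^3$ be a smooth convex domain with positive Gauss curvature. If $K$ has no hot spots, then neither does any convex domain sufficiently close to $K$.

More generally, the conclusion holds for any convex domain $K\subseteq\Rbb^3$ whose second Neumann eigenfunctions attain their extrema only at smooth boundary points of positive Gauss curvature.
\end{thm}

Thus if convex counterexamples in $\Rbb^3$ converge to a smooth, positively curved domain, then their interior extrema cannot escape to the boundary, and the limit is a counterexample too.

\subsection{Limits of interior critical points}
All of the results above come from one statement about how interior critical points can approach the boundary. We write $|H|$ for the Hilbert--Schmidt norm of a matrix.

\begin{defn}[Pinched critical points]\label{pinchdef}
Let $H$ be a symmetric $n\times n$ matrix with a unit eigenvector $\nu$. We call $H$ \textit{pinched} with respect to $\nu$ if
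$$(n-2)|H|^2<(\tr H)^2\qquad\text{and}\qquad(\nu\cdot H\nu)\tr H>0.$$
A smooth point $q\in\partial K$ is a \textit{pinched critical point} of a Neumann eigenfunction $u$ if $\nabla u(q)=0$ and $D^2u(q)$ is pinched with respect to the normal at $q$.
\end{defn}

\begin{nota}
We write $(K_j,u_j)\to(K,u)$ if $K_j\to K$ are convex domains, $u_j$ and $u$ are second Neumann eigenfunctions of $K_j$ and $K$, $\sup|u_j|=1$, and $u_j\to u$ locally uniformly in $K$.
\end{nota}

\begin{thm}\label{mainthm}
Suppose that $(K_j,u_j)\to(K,u)$. Let $p_j\in K_j$ be critical points of $u_j$ that converge to a smooth point $q\in\partial K$.
\begin{enumerate}
\item The point $q$ is a critical point of $u$, and it is not pinched.
\item If $n=3$ and each $p_j$ is a global extremum of $u_j$, then $\partial_\nu^2u(q)=0$.
\end{enumerate}
\end{thm}

\begin{coro}\label{criterion}
Let $K$ be a smooth convex domain. Suppose that every critical point in $\overline K$ of every second Neumann eigenfunction of $K$ lies on $\partial K$ and is pinched. Then $K$ has a neighborhood with the property stated in Theorem \ref{ellthm}.
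\end{coro}

The idea of the proof is as follows. At every small scale larger than $\operatorname{dist}(p_j,\partial K_j)$, the domain $K_j$ looks like a half-space and $u_j$ looks like a quadratic polynomial. The Hessian $H$ of this polynomial is close to $D^2u(q)$ at the largest of these scales. At the smallest, its normal entry is close to zero, because $p_j$ is critical. The Hessian changes little from one scale to the next, but the number of scales is unbounded, so the changes may add up. Convexity restricts them in two ways. As the scale decreases, $|H|$ essentially cannot increase. Moreover, a small positive normal entry essentially cannot decrease while the tangential eigenvalues all exceed it. These two restrictions keep a pinched matrix from ever reaching normal entry zero.

The quantity that we differentiate is a Gaussian version of Weiss's energy \cite{weiss}, and following a quadratic polynomial from scale to scale is a familiar device in free boundary problems; see \cite{ASW}. Convexity enters the first restriction through an inequality of Cordero-Erausquin, Fradelizi and Maurey \cite{CFM}.

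\section{Some preparatory results}\label{prep}
We first record the regularity that is available on an arbitrary convex domain.

\begin{lem}\label{gradient}
Let $u$ solve (\ref{neumann}) on a convex domain $K$, with $|u|\leq1$. Then $u$ is Lipschitz and belongs to $H^2(K)$. If $x_0\in\partial K$, $\mu r^2\leq1$ and $|K\cap B(x_0,r)|\geq\theta r^n$, then for every $c\in\Rbb$,
$$\sup_{K\cap B(x_0,r)}|\nabla u|\leq C(n,\theta)\Big(r^{-1-n/2}\|u-c\|_{L^2(K\cap B(x_0,8r))}+\mu r\Big).$$
\end{lem}
\begin{proof}
The $H^2$ regularity is Theorem 3.2.1.3 of \cite{grisvard}. For the estimate we use the case $p=2$ of the main theorem of \cite{BL}. It concerns a convex domain $\Omega\subseteq\Rbb^m$, a point $x_0\in\partial\Omega$, and an $H^1$ function $h$ that is harmonic in $\Omega\cap B(x_0,4r)$ with zero Neumann data on $\partial\Omega\cap B(x_0,4r)$. It states that
$$\sup_{\Omega\cap B(x_0,r)}|\nabla h|^2\leq Cr^{-m}\int_{\Omega\cap B(x_0,4r)}|\nabla h|^2,$$
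where $C$ depends only on $m$ and a lower bound for $r^{-m}|\Omega\cap B(x_0,r)|$.

Apply this to $h(x,t)=u(x)\cosh(\sqrt\mu\,t)$ on $K\times(-10r,10r)$, where $|h-u|\leq C\mu r^2$. Caccioppoli's inequality for $h-c$ then gives the stated estimate. Together with interior estimates, it shows that $u$ is Lipschitz.
\end{proof}

\begin{lem}\label{compactness}
Let $K_j\to K$ be convex domains, and let $u_j$ be second Neumann eigenfunctions of $K_j$ with $\sup|u_j|=1$. Then the $u_j$ are uniformly Lipschitz, and $\mu_2(K_j)\to\mu_2(K)$. Along a subsequence, $(K_j,u_j)\to(K,u)$ for some $u$.
\end{lem}
\begin{proof}
Restrictions of functions in $C^\infty(\Rbb^n)$ are dense in $H^1(K)$. Using them as test functions on $K_j$ gives $\limsup\mu_2(K_j)\leq\mu_2(K)$. For large $j$ the domains $K_j$ contain a fixed ball and lie in a fixed ball. Hence Lemma \ref{gradient}, at a fixed radius, and interior estimates give a uniform Lipschitz bound.

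Extend the $u_j$ to uniformly Lipschitz functions on $\Rbb^n$. Pass to a subsequence along which they converge locally uniformly to some $u$ and the eigenvalues converge to some $\mu$. Then $\sup_K|u|=1$ and $\int_Ku=0$. The gradients are bounded and converge on compact subsets of $K$, so $u$ solves (\ref{neumann}) weakly. Since $u$ is not constant, $\mu\geq\mu_2(K)$. This argument applies to every subsequence, so the lemma follows.
\end{proof}

Note that if $(K_j,u_j)\to(K,u)$, then $u_j(x_j)\to u(x)$ whenever $x_j\in\overline{K_j}$ and $x_j\to x$.

The next lemma improves the Gaussian Poincar\'e inequality by a factor of two. It was proved in \cite{CFM} for every probability measure that has a log-concave density with respect to the standard Gaussian measure.

\begin{lem}\label{CFM}
Let $\Omega$ be a convex domain, equipped with the probability measure proportional to $e^{-|x|^2/2}dx$. If $\chi$ is Lipschitz and $\Ebb\nabla\chi=0$, then $2\Var\chi\leq\Ebb|\nabla\chi|^2$.
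\end{lem}

Finally, we look at the Hessian at a smooth boundary point.

\begin{lem}\label{boundarymax}
Let $u$ solve (\ref{neumann}) with $\mu>0$, and let $q\in\partial K$ be a smooth point. If $\nabla u(q)=0$, then the normal at $q$ is an eigenvector of $D^2u(q)$. If $q$ is a global extremum of $u$ and the Gauss curvature at $q$ is positive, then $\partial_\nu^2u(q)\neq0$.
\end{lem}
\begin{proof}
Choose coordinates $(y,x_n)$ in which $q=0$ and $K$ is locally $\{x_n>g(y)\}$, with $\nabla g(0)=0$. The boundary condition reads
$$\partial_nu(y,g(y))=\nabla g(y)\cdot(\nabla_yu)(y,g(y)).$$
If $\nabla u(0)=0$, then differentiating once at $y=0$ gives $\partial_i\partial_nu(0)=0$ for $i<n$. This is the first statement.

For the second, we may assume that $q$ is a global minimum, so that $u(0)<0$ and $\nabla u(0)=0$. Suppose that $\partial_n^2u(0)=0$. The matrix $A=D_y^2u(0)$ is then positive semidefinite with trace $-\mu u(0)>0$. Applying $\Delta_y$ to the boundary condition gives
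$$\Delta_y\partial_nu(0)=2\tr\big(D^2g(0)A\big)>0.$$
Since $\Delta\partial_nu(0)=-\mu\partial_nu(0)=0$, we get $\partial_n^3u(0)<0$. Thus $u(te_n)<u(0)$ for small $t>0$, which is a contradiction.
\end{proof}

\section{A monotonicity inequality}\label{mono}
In this section, $K$ is a convex domain contained in $\Rbb^n_+=\{x_n>0\}$ with $0\in\partial K$, and $u$ solves (\ref{neumann}). We fix $d>0$ and $M\geq1$ such that
\begin{equation}\label{growth}
|\nabla u(x)|\leq M(d+|x|)\qquad\text{for all }x\in K.
\end{equation}
Constants in this section depend only on $n$.

\begin{nota}\label{scales}
For $r>0$, let $\Omega_r=r^{-1}K$, and define on $\Omega_r$
$$f_r(x)=\frac{u(rx)-u(0)}{r^2},\qquad\psi_r=x\cdot\nabla f_r-2f_r.$$
A dot denotes $r\partial_r$, so that $\dot f_r=\psi_r$. Let $\gamma(x)=e^{-|x|^2/2}$ and $Z=\int_{\Omega_r}\gamma$. The symbols $\Ebb$, $\Var$ and $\Cov$ refer to the probability measure $Z^{-1}\gamma\,dx$ on $\Omega_r$. We set
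$$\Bcal(\phi,\chi)=\Ebb(\nabla\phi\cdot\nabla\chi)-2\Cov(\phi,\chi)$$
and
$$V(r)=\Var f_r,\qquad W(r)=\Bcal(f_r,f_r),\qquad S(r)=\Cov(f_r,x_n^2).$$
Errors will be measured by
$$\beta(r)=\mu r^2+\int_{\partial\Omega_r}(x\cdot\nu)e^{-|x|^2/8},\qquad\delta(R)=\int_0^R\beta(r)\frac{dr}r.$$
\end{nota}

By convexity, $x\cdot\nu\geq0$. The boundary integral in $\beta$ vanishes for a cone, and in general it equals $-r\partial_r\int_{\Omega_r}e^{-|x|^2/8}$. Therefore
\begin{equation}\label{deltabound}
\delta(R)\leq\mu R^2+\int_{\Rbb^n_+\setminus\Omega_R}e^{-|x|^2/8}\,dx.
\end{equation}
Thus the total error over all scales below $R$ is small if $R$ is small and $K$ is nearly a half-space at the single scale $R$.

\begin{defn}[Flat scales]
We call $r$ \textit{flat} if $\mu r^2\leq1$, $B(e_n/2,1/4)\subseteq\Omega_r$, $\Ebb x_n\geq\frac12$, and $\Var(b\cdot x)\geq\frac34|b|^2$ for all $b\perp e_n$.
\end{defn}

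For the half-space itself, $\Ebb x_n=\sqrt{2/\pi}$ and $\Var(b\cdot x)=|b|^2$. At a flat scale, $Z$ is bounded below. For $r\geq d$, (\ref{growth}) gives
\begin{equation}\label{fgrowth}
|\nabla f_r|\leq M(1+|x|),\qquad|f_r|+|\psi_r|\leq CM(1+|x|)^2.
\end{equation}

\begin{lem}\label{identities}
Let $\chi\in H^1(\Omega_r)$, and let $P$ be a homogeneous quadratic polynomial. Then
\begin{align}
\Bcal(f_r,\chi)&=\Cov(\psi_r,\chi)+\mu r^2\Cov(f_r,\chi),\label{Bf}\\
\Bcal(\chi,P)&=\frac1Z\int_{\partial\Omega_r}(\chi-\Ebb\chi)(\partial_\nu P)\gamma.\label{BP}
\end{align}
If $r\geq d$ is flat, then
\begin{equation}\label{odes}
\begin{aligned}
\dot V&=2W+O(M^2\beta),\\
\dot W&=2\Var\psi_r+O(M^2\beta),\\
\dot S&=\Bcal(f_r,x_n^2)+O(M\beta).
\end{aligned}
\end{equation}
\end{lem}
\begin{proof}
The function $f_r$ solves $-\Delta f_r=\mu u(0)+\mu r^2f_r$ with Neumann conditions. Testing this equation with $(\chi-\Ebb\chi)\gamma$ gives (\ref{Bf}). Formula (\ref{BP}) is the divergence theorem for the field $(\chi-\Ebb\chi)\gamma\nabla P$, since $\Delta P$ is constant and $x\cdot\nabla P=2P$.

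Now let $G\in H^1(K)$ and let $w$ be smooth. By changing variables to $K$, differentiating, and applying the divergence theorem, we find
\begin{align*}
r\partial_r\int_{\Omega_r}G(rx)w&=-\int_{\Omega_r}G(rx)\operatorname{div}(xw)\\
&=\int_{\Omega_r}r\partial_r[G(rx)]\,w-\int_{\partial\Omega_r}G(rx)(x\cdot\nu)w.
\end{align*}
Take $w$ to be a polynomial times $\gamma$. It follows that
$$r\partial_r\,\Ebb F_r=\Ebb\dot F_r+O(\Lambda\beta)$$
whenever $F_r(x)$ is a polynomial times $r^{-k}G(rx)$ and $|F_r|\leq\Lambda(1+|x|)^4$. By Lemma \ref{gradient} and (\ref{fgrowth}), this applies to $f_r$, $f_r^2$, $|\nabla f_r|^2$, $x_n^2$ and $x_n^2f_r$. Hence, up to the errors stated in (\ref{odes}),
$$\dot V=2\Cov(\psi_r,f_r),\qquad\dot W=2\Bcal(f_r,\psi_r),\qquad\dot S=\Cov(\psi_r,x_n^2).$$
To finish, use (\ref{Bf}) with $\chi=f_r$, $\psi_r$ and $x_n^2$. The second choice is allowed because $u\in H^2(K)$.
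\end{proof}

If $W$ were non-negative, then $V$ would be almost increasing. The next lemma shows that $W$ can be substantially negative only when it is increasing rapidly.

\begin{lem}\label{gap}
If $r\geq d$ is flat, then $W(r)\geq-\frac32\Var\psi_r-CM^2\beta(r)$.
\end{lem}
\begin{proof}
Since $\Ebb x_n\geq\frac12$, we can write $\Ebb\nabla f_r=a\,\Ebb x+b$ with $b\perp e_n$ and $|a|+|b|\leq CM$. Put $P=|x|^2/2$ and $\ell=b\cdot x$. The gradient of $f_r-\ell-aP$ has mean zero, so Lemma \ref{CFM} gives
$$0\leq\Bcal(f_r-\ell,f_r-\ell)-a\,\Bcal(2f_r-2\ell-aP,P).$$
Because $\partial_\nu P=x\cdot\nu$, formula (\ref{BP}) shows that the last term is $O(M^2\beta)$. Expanding the first term and using (\ref{Bf}), we obtain
$$W\geq2\Cov(\psi_r,\ell)+2\Var\ell-|b|^2-CM^2\beta.$$
Flatness gives $2\Var\ell-|b|^2\geq\frac23\Var\ell$, and completing the square gives
\[
2\Cov(\psi_r,\ell)+\tfrac23\Var\ell\geq-\tfrac32\Var\psi_r.\qedhere
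\]
\end{proof}

\begin{prop}\label{monotone}
Suppose that every scale in $[d,R]$ is flat, and put
$$\Gamma=|W(d)|+M^2\delta(R).$$
Then for all $r\in[d,R]$,
$$W(r)\geq-C\Gamma\qquad\text{and}\qquad V(r)\leq V(R)+C\Gamma.$$
\end{prop}
\begin{proof}
By (\ref{odes}) and Lemma \ref{gap}, $\dot W\geq-\frac43W-CM^2\beta$. Integrating from $d$ gives
$$W(r)\geq-\Big(\frac dr\Big)^{4/3}|W(d)|-CM^2\int_d^r\Big(\frac sr\Big)^{4/3}\beta(s)\frac{ds}s.$$
This proves the first inequality. By Fubini's theorem, it also shows that the integral of the negative part of $W$ over $[d,R]$, with respect to $dr/r$, is at most $C\Gamma$. The second inequality follows by integrating $\dot V=2W+O(M^2\beta)$ from $r$ to $R$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{mainproof}
Let $K_j,u_j,p_j$ and $q$ be as in Theorem \ref{mainthm}. Let $q_j\in\partial K_j$ be a point nearest to $p_j$, and put $d_j=|p_j-q_j|$. Then $0<d_j\to0$. Apply rigid motions so that $q_j=0$ and $p_j=d_je_n$. Along a subsequence these motions converge, so we may assume that $q=0$. The ball $B(p_j,d_j)\subseteq K_j$ touches $\partial K_j$ at the origin, and hence $K_j\subseteq\Rbb^n_+$. It follows that $K\subseteq\Rbb^n_+$ and that $\{x_n=0\}$ is tangent to $\partial K$ at the origin.

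We apply Section \ref{mono} to $(K_j,u_j)$ with $d=d_j$ and
$$M_j=1+\sup_{x\in K_j}\frac{|\nabla u_j(x)|}{d_j+|x|},$$
and we add a subscript $j$ to the objects of Notation \ref{scales}. Constants may now depend on the sequence $(K_j,u_j,p_j)$, but not on $j$ or on the scale. A sequence of scales $(r_j)$, indexed by any infinite set of $j$'s, is \textit{admissible} if $d_j\leq r_j\to0$.

\begin{lem}\label{halfspace}
If $r_j\to0$, then every compact subset of $\Rbb^n_+$ lies in $\Omega_{j,r_j}$ for large $j$. Moreover, for each $\eta>0$ there is $R>0$ such that, for all large $j$, every scale in $(0,R]$ is flat and $\delta_j(R)<\eta$.
\end{lem}
\begin{proof}
Let $X\subseteq\Rbb^n_+$ be compact. Since the origin is a smooth point, $sX\subseteq K$ for some $s>0$. Hence $sX\subseteq K_j$ for large $j$, and by convexity $rX\subseteq K_j$ for all $r\in(0,s]$. This proves the first statement. The second follows by taking $X$ sufficiently large and using (\ref{deltabound}).
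\end{proof}

\begin{lem}\label{blowup}
Every admissible sequence has a subsequence along which $f_{j,r_j}/M_j$ converges, locally uniformly in $\Rbb^n_+$, to a polynomial
$$\phi(x)=b\cdot x+\tfrac12x\cdot Hx,$$
where $b\perp e_n$ and $H$ is symmetric with $e_n$ as an eigenvector. Along this subsequence, $W_j(r_j)/M_j^2\to-|b|^2$. If $r_j=d_j$, then $b=0$ and $H_{nn}=0$. In particular, $W_j(d_j)=o(M_j^2)$.
\end{lem}
\begin{proof}
The functions $f_{j,r_j}/M_j$ vanish at the origin and have gradients bounded by $1+|x|$. Their Laplacians are $-\mu_2(K_j)u_j(r_jx)/M_j$, and along a subsequence these converge locally uniformly to a constant. Along a further subsequence, the functions and their gradients converge locally uniformly in $\Rbb^n_+$. By dominated convergence, the limit $\phi$ has constant Laplacian and satisfies the Neumann condition weakly.

The even extension of $\phi$ to $\Rbb^n$ has constant Laplacian and at most quadratic growth. By Liouville's theorem it is a polynomial of degree at most two. It is even in $x_n$ and vanishes at the origin, so it has the stated form.

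Dominated convergence also shows that $W_j(r_j)/M_j^2$ tends to $\Bcal(\phi,\phi)$, computed on $\Rbb^n_+$. The quadratic part of $\phi$ satisfies the Neumann condition, so by (\ref{BP}) it makes no contribution. The limit is therefore $|b|^2-2|b|^2$.

If $r_j=d_j$, then $\nabla f_{j,d_j}(e_n)=0$. Hence $0=\nabla\phi(e_n)=b+H_{nn}e_n$.
\end{proof}

\begin{lem}\label{bounded}
The sequence $M_j$ is bounded, and $\nabla u(0)=0$.
\end{lem}
\begin{proof}
Let $\eta>0$, and take $R\leq1$ as in Lemma \ref{halfspace}. For large $j$ and $r\in[d_j,R]$, Lemma \ref{gradient} gives
$$\sup_{K_j\cap B(0,r)}|\nabla u_j|\leq Cr\big(1+V_j(r)^{1/2}\big).$$
For $|x|\geq R$ we have $|\nabla u_j(x)|/|x|\leq C/R$ by Lemma \ref{compactness}. Also $V_j(R)\leq4R^{-4}$, since $|u_j|\leq1$. Proposition \ref{monotone} and Lemma \ref{blowup} now give
$$M_j^2\leq CR^{-2}+C\sup_{[d_j,R]}V_j\leq CR^{-4}+C\big(o(1)+\eta\big)M_j^2,$$
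where $C$ does not depend on $\eta$ or $R$. For small $\eta$ the last term can be absorbed, so $M_j$ is bounded. Letting $j\to\infty$ in (\ref{growth}) gives $|\nabla u(x)|\leq C|x|$.
\end{proof}

We say that an admissible sequence has \textit{limit matrix} $H$ if $H$ is symmetric and $f_{j,r_j}\to\frac12x\cdot Hx$ locally uniformly in $\Rbb^n_+$.

\begin{lem}\label{limitmatrices}
Every admissible sequence has a subsequence with a limit matrix. Moreover:
\begin{enumerate}
\item If $(r_j)$ has limit matrix $H$, then $e_n$ is an eigenvector of $H$, $\tr H=\Delta u(0)$, and $S_j(r_j)\to H_{nn}$.
\item If $r_j\leq r_j'$ have limit matrices $H$ and $H'$, then $|H|\leq|H'|$.
\item We have $S_j(d_j)\to0$ and $f_{j,d_j}(e_n)\to0$.
\item The matrix $D^2u(0)$ is a limit matrix.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(r_j)$ be admissible. By Lemmas \ref{halfspace}, \ref{blowup} and \ref{bounded}, Proposition \ref{monotone} applies with $R=r_j$ for large $j$, and the quantity $\Gamma$ tends to zero. Thus $\liminf W_j(r_j)\geq0$, which forces $b=0$ in Lemma \ref{blowup}. Passing to a subsequence along which $M_j$ converges, we obtain a limit matrix $H$. It has $e_n$ as an eigenvector, and its trace is $-\mu_2(K)u(0)=\Delta u(0)$.

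Functions that are even in $x_n$ have the same Gaussian averages on $\Rbb^n_+$ as on $\Rbb^n$. Dominated convergence therefore gives $S_j(r_j)\to H_{nn}$ and $V_j(r_j)\to\frac12|H|^2$. This proves (1), and (2) follows from Proposition \ref{monotone} with $R=r_j'$. Statement (3) follows from Lemma \ref{blowup}.

For (4), note that $r^{-2}(u(rx)-u(0))\to\frac12x\cdot D^2u(0)x$ as $r\to0$, because $\nabla u(0)=0$. So it suffices to let $r_j$ tend to zero slowly enough.
\end{proof}

We come to the second restriction described in the introduction. We write points as $x=(y,x_n)$, and we let $A(H)$ denote the upper left $(n-1)\times(n-1)$ block of $H$.

\begin{lem}\label{barrier}
There is a constant $C_*$ with the following property. Suppose that an admissible sequence $(r_j)$ has limit matrix $H$, and that the least eigenvalue $a$ of $A(H)$ satisfies $a>\max\{H_{nn},0\}$. Then $\dot S_j(r_j)\leq C_*\beta_j(r_j)$ for all large $j$.
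\end{lem}
\begin{proof}
Fix $\rho>0$ such that $K$ contains the disk $\{|y|\leq2\rho,\ x_n=\rho\}$. For large $j$, so does $K_j$. Over this disk, the lower part of $\partial K_j$ is the graph of a convex function $g_j$ with $0\leq g_j<\rho$ and $g_j(0)=0$. Hence $g_j$ is $1$-Lipschitz on $\{|y|\leq\rho\}$. Write $r=r_j$, $f=f_{j,r}$ and $\beta=\beta_j(r)$, and put
$$g(y)=\frac1r\min_{|z|\leq\rho}\big(g_j(z)+|ry-z|\big),\qquad y\in\Rbb^{n-1}.$$
Then $g$ is convex, non-negative and $1$-Lipschitz, with $g(0)=0$. By Lemma \ref{halfspace}, $g\to0$ locally uniformly as $j\to\infty$.

The graph of $g$ coincides with $\partial\Omega_{j,r}$ in $\{|y|<\rho/r,\ x_n<\rho/r\}$. The remaining parts of these two surfaces lie in $\{|x|\geq\rho/r\}$. Because of the Gaussian weights, they contribute $O(r^2)=O(\beta)$ to each integral below. On the graph, $\nu$ times the area element equals $(\nabla g,-1)\,dy$. So (\ref{odes}) and (\ref{BP}) give
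\begin{equation}\label{Sdot}
\dot S_j(r)=-\frac2Z\int_{\Rbb^{n-1}}Fg\gamma\,dy+O(\beta).
\end{equation}
Here $\gamma=e^{-|y|^2/2}$, and $F(y)=(f(y,g(y))-\Ebb f)e^{-g(y)^2/2}$ for $|y|<\rho/r$, with $F=0$ elsewhere. The implied constant does not depend on the sequence $(r_j)$.

By (\ref{fgrowth}), $|F|\leq C(1+|y|^2)$, and $F$ converges locally uniformly to
$$F_0(y)=\tfrac12\big(y\cdot Ay-\tr A-H_{nn}\big),\qquad A=A(H).$$
Thus $\sup|F-F_0|/(1+|y|^4)\to0$.

Let $I=\int g\gamma\geq0$. Integrating the divergence of $|y|^{2k}g\gamma\,y$ gives, for $k=0,1$,
\begin{equation}\label{moments}
\int|y|^{2k+2}g\gamma=(n+2k)\int|y|^{2k}g\gamma+\int|y|^{2k}(y\cdot\nabla g-g)\gamma.
\end{equation}
On the graph, $(y\cdot\nabla g-g)\,dy$ is $x\cdot\nu$ times the area element, and $|x|^2\leq2|y|^2$. Hence the last integral in (\ref{moments}) lies between $0$ and $C\beta$. It follows that $\int(1+|y|^4)g\gamma\leq C(I+\beta)$, and so
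\begin{equation}\label{replace}
\int Fg\gamma=\int F_0g\gamma+o(1)(I+\beta).
\end{equation}

The matrix $\Sigma=\int(y\otimes y-\mathrm{Id})g\gamma$ is the Hessian at the origin of the convex function $g*\gamma$, so it is positive semidefinite. By (\ref{moments}) with $k=0$, we have $\tr\Sigma\geq I$. Therefore
$$\int F_0g\gamma=\tfrac12\big(\tr(A\Sigma)-H_{nn}I\big)\geq\tfrac12(a-H_{nn})I.$$
Since $a>H_{nn}$, (\ref{replace}) shows that $\int Fg\gamma\geq-\beta$ for large $j$. The lemma now follows from (\ref{Sdot}).
\end{proof}

\begin{prop}\label{notpinched}
No limit matrix is pinched with respect to $e_n$.
\end{prop}
\begin{proof}
Suppose that $(r_j')$ has a pinched limit matrix $H'$. After changing the signs of all the eigenfunctions if necessary, $T=\tr H'$ and $H'_{nn}$ are positive. Consider the compact set of symmetric matrices $H$ that have $e_n$ as an eigenvector and satisfy $\tr H=T$ and $|H|\leq|H'|$.

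If $H$ belongs to this set and $H_{nn}=0$, then $A(H)$ is positive definite. Indeed, otherwise $n-2$ of its eigenvalues would have sum at least $T$, and we would get $|H|^2\geq T^2/(n-2)>|H'|^2$. By compactness, there is $\kappa\in(0,H'_{nn})$ such that all eigenvalues of $A(H)$ exceed $\kappa$ whenever $H$ belongs to the set and $0\leq H_{nn}\leq\kappa$.

For large $j$ we have $S_j(d_j)<\kappa/2$ and $S_j(r_j')>\kappa$. Hence there is a subinterval of $[d_j,r_j']$ on which $S_j$ starts at $\kappa/2$, ends at $\kappa$, and stays between these values. The integral of $\dot S_j-C_*\beta_j$ over this subinterval, with respect to $dr/r$, is at least $\kappa/2-C_*\delta_j(r_j')$. This is positive for large $j$. So we can choose $r_j\in[d_j,r_j']$ with
$$\kappa/2\leq S_j(r_j)\leq\kappa\qquad\text{and}\qquad\dot S_j(r_j)>C_*\beta_j(r_j).$$
By Lemma \ref{limitmatrices}, a subsequence of $(r_j)$ has a limit matrix $H$ in the set above with $\kappa/2\leq H_{nn}\leq\kappa$. All eigenvalues of $A(H)$ then exceed $H_{nn}$, and this contradicts Lemma \ref{barrier}.
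\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Part (1) follows from Lemma \ref{bounded}, Lemma \ref{limitmatrices}(4) and Proposition \ref{notpinched}.

For part (2), we may pass to a subsequence and change signs so that each $p_j$ is a global minimum. For $r\geq d_j$ we then have
$$f_{j,r}\geq\frac{u_j(p_j)-u_j(0)}{r^2}\geq-|f_{j,d_j}(e_3)|.$$
By Lemma \ref{limitmatrices}(3), every limit matrix is therefore positive semidefinite.

Suppose that $c=\partial_3^2u(0)$ is not zero. Then $0<c\leq T$, where $T=\Delta u(0)$. By parts (1), (3) and (4) of Lemma \ref{limitmatrices} and the intermediate value theorem, there is an admissible sequence with $S_j(r_j)=c/2$. A subsequence has a limit matrix $H$ with $0<H_{33}<T=\tr H$. This matrix is positive semidefinite and has at least two positive eigenvalues, so $|H|^2<T^2$. Since $n=3$, it is pinched. This contradicts Proposition \ref{notpinched}.
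\end{proof}

\begin{proof}[Proof of Corollary \ref{criterion}]
Suppose that the conclusion fails. By Lemma \ref{compactness}, there are $(K_j,u_j)\to(K,u)$ and critical points $p_j\in K_j$ of $u_j$ converging to some $q\in\overline K$. If $q\in K$, then $q$ is an interior critical point of $u$. If $q\in\partial K$, then by Theorem \ref{mainthm} it is a critical point that is not pinched. Both are excluded by hypothesis.
\end{proof}

\section{Proof of Theorem \ref{threethm}}
\begin{proof}[Proof of Theorem \ref{threethm}]
It suffices to prove the second statement. If it fails, then there are $(K_j,u_j)\to(K,u)$ and global extrema $p_j\in K_j$ of $u_j$ converging to some $q\in\overline K$. Then $q$ is a global extremum of $u$. By hypothesis it is a smooth boundary point of positive Gauss curvature. Theorem \ref{mainthm} gives $\partial_\nu^2u(q)=0$, contradicting Lemma \ref{boundarymax}.
\end{proof}

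\begin{remk}
The curvature hypothesis was used only to ensure that $\partial_\nu^2u\neq0$ at the extrema. In any dimension, the same argument shows that having no hot spots is an open condition at $K$ if all global extrema of its second Neumann eigenfunctions are pinched critical points.
\end{remk}

\section{Second Neumann eigenfunctions of ellipsoids}
We now check the hypothesis of Corollary \ref{criterion} for the ellipsoid
$$\Ecal=\Big\{x:\sum_ix_i^2/\alpha_i<1\Big\},\qquad1=\alpha_1\geq\alpha_2\geq\cdots\geq\alpha_n>0.$$
We obtain the eigenfunction as a limit of products of confocal quadrics. This adapts Niven's classical description of ellipsoidal harmonics \cite[Chapter XXIII]{WW}, and the parameters are found by Stieltjes's equilibrium argument \cite{stieltjes}.

\begin{lem}\label{equilibrium}
For each $N\geq1$ there exist $\omega>0$ and $0<z_1<\cdots<z_N$ such that $\sum_m1/z_m=\frac12$ and
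\begin{equation}\label{bethe}
\sum_{i=1}^n\frac1{\alpha_i+z_m}+\frac2{1+z_m}+\sum_{l\neq m}\frac4{z_m-z_l}=\omega\qquad(1\leq m\leq N).
\end{equation}
The number $\sigma=\sum_mz_m^{-2}$ satisfies $\sigma\leq\frac14$ and $\sigma\leq\frac{3(1+\omega)}{4(n+5)}$.
\end{lem}
\begin{proof}
For fixed $\omega>0$, the equations (\ref{bethe}) describe the critical points of
$$\sum_m\Big(\sum_i\log(\alpha_i+z_m)+2\log(1+z_m)-\omega z_m\Big)+4\sum_{l<m}\log(z_m-z_l)$$
on $\{-\alpha_n<z_1<\cdots<z_N\}$. This function has negative definite Hessian, and it tends to $-\infty$ at the boundary and at infinity. So it has a unique critical point, which depends continuously on $\omega$.

Summing (\ref{bethe}) over $m$ gives $1/(\alpha_n+z_1)\leq N\omega$, so $z_1\to\infty$ as $\omega\to0$. Multiplying by $\alpha_n+z_m$ before summing gives $\omega(\alpha_n+z_1)\leq n+2N$, so $z_1<0$ for large $\omega$. As $\omega$ runs from $0$ to the first zero of $z_1$, the sum $\sum1/z_m$ runs from $0$ to $\infty$. We choose $\omega$ so that it equals $\frac12$. Then $z_m\geq2$ for all $m$, and $\sigma\leq\frac14$.

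Finally, divide (\ref{bethe}) by $z_m$ and sum. The first two terms contribute at least $\frac23(n+2)\sigma$. The third contributes $-4\sum_{l<m}1/(z_lz_m)=2\sigma-\frac12$. Hence $\frac23(n+5)\sigma\leq\frac12(1+\omega)$.
\end{proof}

\begin{lem}\label{product}
The ellipsoid $\Ecal$ has a Neumann eigenfunction $u=x_1G$ with the following properties.
\begin{enumerate}
\item The function $G$ is smooth and positive on $\overline\Ecal$, and it is invariant under every orthogonal symmetry of $\Ecal$.
\item We have $\partial_iG/x_i\leq\partial_1G/x_1$ in $\Ecal$ for all $i$, and $\sum_i\alpha_i^{-1}x_i\partial_iG=-G$ on $\partial\Ecal$.
\item The only critical points of $u$ in $\overline\Ecal$ are $\pm e_1$, and they are pinched.
\end{enumerate}
\end{lem}
\begin{proof}
With the parameters of Lemma \ref{equilibrium}, put
$$R_m=1-\sum_i\frac{x_i^2}{\alpha_i+z_m},\qquad G_N=\prod_{m=1}^NR_m,\qquad u_N=x_1G_N.$$
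On $\overline\Ecal$ we have $z_m/(1+z_m)\leq R_m\leq1$, so $e^{-1/2}\leq G_N\leq1$. Direct computation gives
$$\nabla R_m\cdot\nabla R_l=4\,\frac{R_m-R_l}{z_m-z_l}\quad(l\neq m),\qquad x\cdot\nabla R_m=2R_m-2.$$
If $L_m$ denotes the left side of (\ref{bethe}), the product rule therefore yields
\begin{equation}\label{OU}
\frac{\Delta u_N-\omega\,x\cdot\nabla u_N}{u_N}=-\omega(2N+1)+2\sum_m\frac{\omega-L_m}{R_m}=-\omega(2N+1).
\end{equation}
The field $Y=\sum_i\alpha_i^{-1}x_i\partial_i$ is an outward normal field on $\partial\Ecal$. There we have $R_m=z_m\sum_ix_i^2/(\alpha_i(\alpha_i+z_m))$, and so $YR_m=-2R_m/z_m$. Thus $YG_N=-G_N$ and $Yu_N=0$ on $\partial\Ecal$.

By the boundary condition and symmetry, $e_1$ is a critical point of $u_N$. At this point $-D^2u_N/u_N=-D^2\log u_N$ is diagonal, with entries
\begin{equation}\label{tip}
h_1=2+4\sigma,\qquad h_i=\sum_m\frac2{z_m}\cdot\frac{1+z_m}{\alpha_i+z_m}\in[1,1+2\sigma]\quad(i\geq2).
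\end{equation}
Evaluating (\ref{OU}) at $e_1$ gives $\omega(2N+1)=\sum h_i\leq\frac32(n+1)$. In particular $\omega\to0$ as $N\to\infty$.

For $x\in\mathbb C^n$ we have $|G_N(x)|\leq\prod(1+|x|^2/z_m)\leq e^{|x|^2/2}$. So along a subsequence, $G_N$ converges locally uniformly with all derivatives to an entire function $G$, and $\omega(2N+1)$ converges to some $\mu$. Then $u=x_1G$ solves (\ref{neumann}). Properties (1) and (2) hold for each $G_N$, since
$$\frac{\partial_iG_N}{x_i}=-2G_N\sum_m\frac1{(\alpha_i+z_m)R_m},$$
and they pass to the limit.

On the convex set $\overline\Ecal\cap\{x_1>0\}$ we have
$$D^2\log u_N\leq\sum_m\frac{D^2R_m}{R_m}\leq-\sum_m\frac2{1+z_m}\,\mathrm{Id}\leq-\frac23\,\mathrm{Id}.$$
So $\log u$ is strictly concave there, and $e_1$ is its only critical point. On $\{x_1=0\}$ we have $\partial_1u=G>0$. Since $u$ is odd in $x_1$, its critical points are exactly $\pm e_1$.

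Put $\eta=2/(n+7)$. For large $N$, Lemma \ref{equilibrium} gives $2\sigma\leq2/(n+5)$, so that $1/(1+2\sigma)\geq1-\eta$. By (\ref{tip}), $D^2u(e_1)$ is therefore a non-zero multiple of a diagonal matrix $H$ with $H_{11}=2$ and all other diagonal entries in $[1-\eta,1]$. The mean $\bar h$ of the diagonal entries is at least $1-\eta\geq\frac45$. Hence
$$|H|^2-n\bar h^2\leq\sum_i(H_{ii}-1)^2\leq1+\frac{4(n-1)}{(n+7)^2}\leq\frac98<2\bar h^2.$$
It follows that $(n-2)|H|^2<(n^2-4)\bar h^2<(\tr H)^2$. Since $H$ is positive definite, it is pinched.
\end{proof}

To identify the second eigenspace, we split it by parity and compare mixed Dirichlet--Neumann eigenvalues, as is done for L-tiled domains in \cite{hatcher}.

\begin{lem}\label{eigenspace}
Every second Neumann eigenfunction of $\Ecal$ is a multiple of the function $u$ of Lemma \ref{product} composed with an orthogonal symmetry of $\Ecal$.
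\end{lem}
\begin{proof}
The second eigenspace is spanned by functions that are even or odd in each variable. Let $v\not\equiv0$ be such a function.

Suppose first that $v$ is even in all variables. We use an argument of Klartag \cite{klartag}. Each $\partial_iv$ has mean zero, so the variational characterization of $\mu_2$ and Reilly's formula give
$$\mu_2\int_\Ecal|\nabla v|^2\leq\int_\Ecal|D^2v|^2=\mu_2\int_\Ecal|\nabla v|^2-\int_{\partial\Ecal}\mathrm{II}(\nabla v,\nabla v).$$
The second fundamental form $\mathrm{II}$ is positive definite, so equality holds and $\nabla v=0$ on $\partial\Ecal$. Each $\partial_iv$ then lies in the second Neumann eigenspace and vanishes on the boundary. By unique continuation $\nabla v\equiv0$, which is absurd.

So $v$ is odd in some variable $x_i$. Let $\lambda$ be the first eigenvalue on $\Ecal_+=\Ecal\cap\{x_i>0\}$ with Dirichlet conditions on $\{x_i=0\}$ and Neumann conditions elsewhere, and let $\phi>0$ be its eigenfunction. Then $\lambda\leq\mu_2\leq\mu$, where $\mu$ is the eigenvalue of $u$.

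Put $w=x_iG$. By Lemma \ref{product}, we have $-\Delta w\geq\mu w>0$ in $\Ecal_+$ and $Yw=(\alpha_i^{-1}-1)w$ on $\partial\Ecal$. Green's formula gives
$$(\lambda-\mu)\int_{\Ecal_+}\phi w\geq\int_{\partial\Ecal\cap\{x_i>0\}}\phi\,\partial_\nu w\geq0,$$
and the last inequality is strict if $\alpha_i<1$. Hence $\alpha_i=1$ and $\lambda=\mu_2=\mu$. In this case $w$ is itself a Neumann eigenfunction with eigenvalue $\mu$. Since $\lambda$ is simple, $v$ is a multiple of $w$.

The eigenspace thus consists of the functions $(b\cdot x)G$ with $b$ in the span of the longest axes. The lemma follows from the invariance of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ellthm}]
Every ellipsoid is similar to some $\Ecal$. Lemmas \ref{product} and \ref{eigenspace} show that Corollary \ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
Convex domains with unit volume and bounded surface area have bounded diameter. So by Blaschke's selection theorem and the equality case of the isoperimetric inequality, the domains in (1) are similar to domains close to a ball. In (2), $t^{-1}(K+B(0,t))\to B(0,1)$. In (3), the convex hulls almost surely converge to the ellipsoid. In each case Theorem \ref{ellthm} applies.
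\end{proof}

\section{Second Neumann eigenfunctions of long domains}
It remains to prove Theorem \ref{longthm}. In this section we write points as $x=(x_1,x')$. After a translation and a dilation, we may assume that $x_1$ ranges over $(0,1)$ on $K$ and that $0\in\partial K$. Near the origin, $\partial K$ is then a graph $x_1=\frac12x'\cdot Qx'+O(|x'|^3)$ with $Q$ positive definite. The domain $K^L$ is similar to
$$K_\eps=\{(x_1,\eps x'):x\in K\},\qquad\eps=1/L.$$
The tip of $K_\eps$ is modeled by the paraboloid $\Pi=\{y_1>\frac12y'\cdot Qy'\}$.

\begin{lem}\label{paraboloid}
Suppose that $v$ is smooth on $\overline\Pi$, that $\Delta v=T$ is constant, that $\partial_\nu v=0$ on $\partial\Pi$, and that $|\nabla v|\leq C(1+y_1)$. Then
$$v(y)=v(0)+\frac T{2(n+1)}\big(2y_1^2+|y'|^2\big).$$
\end{lem}
\begin{proof}
The field $(2y_1,y')$ is tangent to $\partial\Pi$, so the right side solves the same problem. The difference $h$ is harmonic with zero Neumann data, and hence it has zero flux through each section $\Pi\cap\{y_1=t\}$. Let $J(t)=\int_{\Pi\cap\{y_1<t\}}|\nabla h|^2$, and let $\bar h(t)$ be the mean of $h$ on the section. Green's formula and the Poincar\'e inequality on the section give
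$$J(t)=\int_{\Pi\cap\{y_1=t\}}(h-\bar h(t))\,\partial_1h\leq C\sqrt t\,J'(t).$$
Unless $J\equiv0$, it follows that $J$ grows at least like $e^{c\sqrt t}$. But $J$ has polynomial growth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{longthm}]
Let $\eps_j\to0$, let $u_j$ be a second Neumann eigenfunction of $K_{\eps_j}$ with $\sup|u_j|=1$, and let $p_j\in\overline{K_{\eps_j}}$ be a critical point of $u_j$. By Corollary \ref{criterion}, it suffices to show that along a subsequence the $p_j$ are pinched boundary points. We pass to subsequences freely. Since the two ends of $K$ play the same role, we may assume that the first coordinate of $p_j$ is at most $\frac12$.

We first identify the one-dimensional limit. Let $a(t)$ be the area of $K\cap\{x_1=t\}$, so that $a(t)\sim ct^{(n-1)/2}$ as $t\to0$. The eigenvalue $\lambda_j$ of $u_j$ is at most $\int a\phi'^2/\int a\phi^2$ for every non-zero Lipschitz function $\phi$ on $[0,1]$ with $\int a\phi=0$. So we may assume that $\lambda_j\to\lambda$.

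On a smooth convex domain, the gradient estimate of Li and Yau \cite{LY} gives $|\nabla u_j|^2\leq\lambda_j\sup u_j^2$. Hence $u_j(x_1,\eps_jx')$ converges uniformly on $K$ to a Lipschitz function $U(x_1)$ with $\sup|U|=1$ and $\int aU=0$. Testing the equations with functions of $x_1$ shows that $\int aU'^2=\lambda\int aU^2$. Thus $\lambda>0$, and $U$ minimizes the quotient above.

It follows that $U$ is monotone, for otherwise $t\mapsto\int_0^t|U'|$ would have the same energy and a larger variance. In particular $U(0)\neq0$, and $\int_0^taU\neq0$ for $0<t<1$. Let $m_j(t)$ be the mean of $\partial_1u_j$ over $K_{\eps_j}\cap\{x_1=t\}$. By the divergence theorem,
\begin{equation}\label{flux}
\frac{m_j(t)}t\longrightarrow-\frac\lambda{t\,a(t)}\int_0^taU\qquad\text{uniformly for }0<t\leq\tfrac12.
\end{equation}
The limit is bounded and bounded away from zero.

Next, put $M_j=1+\sup|\nabla u_j|/(x_1+\eps_j^2)$. Consider any points $\xi_j\in\overline{K_{\eps_j}}$ with first coordinates $t_j\leq\frac12$. We rescale in one of two ways. In both, the rescaled boundaries converge smoothly on compact sets, so Schauder estimates give local $C^2$ convergence up to the boundary.

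\textit{Case 1: $t_j/\eps_j^2\to\infty$.} Let $w_j=\eps_j\sqrt{t_j}$, so that $w_j/t_j\to0$. The domains $(K_{\eps_j}-\xi_j)/w_j$ converge to a cylinder, parallel to the first axis, with smooth bounded convex cross-section. The functions
$$v_j(y)=\frac{u_j(\xi_j+w_jy)-u_j(\xi_j)}{M_jw_jt_j}$$
converge to a harmonic function with zero Neumann data and bounded gradient. By separation of variables, the limit is a multiple of $y_1$. Averaging over a section, we conclude that
\begin{equation}\label{cylinder}
\frac{\nabla u_j(\xi_j)}{M_jt_j}-\frac{m_j(t_j)}{M_jt_j}\,e_1\longrightarrow0.
\end{equation}

\textit{Case 2: $t_j/\eps_j^2$ is bounded.} The points $\xi_j/\eps_j^2$ are then bounded, and the domains $\eps_j^{-2}K_{\eps_j}$ converge to $\Pi$. By Lemma \ref{paraboloid},
\begin{equation}\label{tiplimit}
v_j(y)=\frac{u_j(\eps_j^2y)-u_j(0)}{M_j\eps_j^4}\longrightarrow\frac T{2(n+1)}\big(2y_1^2+|y'|^2\big),
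\end{equation}
where $T=-\lambda U(0)\lim M_j^{-1}$.

We claim that $M_j$ is bounded. Suppose that $M_j\to\infty$, and let $\xi_j$ attain the supremum in the definition of $M_j$. Then $t_j\to0$, because the gradients are uniformly bounded. In Case 1, the first term of (\ref{cylinder}) has length tending to $1$, while the second tends to $0$ by (\ref{flux}). In Case 2, we have $T=0$, while $|\nabla v_j(\xi_j/\eps_j^2)|\geq1-M_j^{-1}$. Both are impossible, which proves the claim.

Finally, take $\xi_j=p_j$. Since $M_j$ is bounded, (\ref{flux}) and (\ref{cylinder}) rule out Case 1. In Case 2 we have $T\neq0$, so (\ref{tiplimit}) forces $p_j/\eps_j^2\to0$. For large $j$, the Hessian of $v_j$ is definite on the convex set $\eps_j^{-2}\overline{K_{\eps_j}}\cap B(0,1)$, so $v_j$ has at most one critical point there. On the other hand, the restriction of $v_j$ to the boundary has a local extremum near the origin, and this is a critical point by the Neumann condition. Therefore $p_j\in\partial K_{\eps_j}$.

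After normalization, the Hessians at the points $p_j$ converge to $\operatorname{diag}(2,1,\dots,1)$. This matrix is positive definite, and $(n-2)(n+3)<(n+1)^2$. So $p_j$ is pinched for large $j$.
\end{proof}

\end{document}
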